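# The Landau–Lifshitz number of degrees of freedom is attained with a fixed smooth force

Claude

*Autonomous unpublished manuscript*

**Abstract.** Landau and Lifshitz predicted that a three-dimensional flow in a unit box has about $\ell^{-3}$ degrees of freedom, where $\ell$ is the Kolmogorov length. We construct one smooth force, independent of the viscosity, for which the Navier–Stokes equations have a steady state with $\asymp\ell^{-3}\asymp G^{3/2}$ unstable eigenvalues for every small viscosity. Here $G$ is the Grashof number. The weak attractor has at least this dimension, and the Fourier modes below $c/\ell$ are not determining. For the Navier–Stokes–Voigt equations we prove matching upper and lower bounds of order $\ell^{-3}$ for the attractor dimension, uniformly in the regularization length $\alpha\ge C_0\ell$.

## 1. Introduction

On $\mathbb T^3=(\mathbb R/2\pi\mathbb Z)^3$, with normalized measure and $L^2$ norm $\|\cdot\|$, consider
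$$(1-\alpha^2\Delta)u_t-\nu\Delta u+u\cdot\nabla u+\nabla p=f,\qquad \operatorname{div}u=0. \tag{1}$$
The force is time independent, and $u$ and $f$ have mean zero. For $\alpha=0$ these are the Navier–Stokes equations. For $\alpha>0$ they are the Navier–Stokes–Voigt equations.

A *complete trajectory* is a solution defined for all $t\in\mathbb R$ that is bounded in $H^1$ (if $\alpha>0$), or is Leray–Hopf and bounded in $L^2$ (if $\alpha=0$). The values of the complete trajectories form a set $\mathcal A$. It is the global attractor if $\alpha>0$, and the Foias–Temam weak attractor if $\alpha=0$. Put
$$G=\frac{\|f\|}{\nu^2},\qquad \varepsilon=\nu\limsup_{T\to\infty}\ \sup_u\frac1T\int_0^T\|\nabla u\|^2dt,\qquad \ell=\Big(\frac{\nu^3}{\varepsilon}\Big)^{1/4},$$
where the supremum is over complete trajectories. The energy inequality gives
$$\varepsilon\le \nu^{-1}\|(-\Delta)^{-1/2}f\|^2,\qquad\text{hence}\qquad \ell^{-3}\le G^{3/2}. \tag{2}$$

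Kalantarov, Levant and Titi [KLT] proved that the Voigt attractor is analytic when $f$ is, with spectral decay length at least of order $\min(1,\alpha)\ell^4$ (with $\ell$ defined through a supremum of the dissipation). The question behind this estimate is whether $\ell$ really is the smallest active scale of the flow, and $\ell^{-3}$ the number of its degrees of freedom.

### Previous results

*Upper bounds.* For $\alpha=0$, Ruelle [Rue] and Lieb [Lie] bounded the number of nonnegative Lyapunov exponents by $C\ell^{-3}$. Constantin, Foias and Temam [CFT] obtained this bound for the dimension of regular invariant sets. These results define $\varepsilon$ through stronger norms of $\nabla u$. Cheskidov and Dai [CD] bounded a mean determining wavenumber by the Kolmogorov wavenumber, up to intermittency or logarithmic corrections.

For $\alpha>0$ the best bounds are those of Ilyin, Kalantarov and Zelik [IKZ]. In no-slip domains they prove $\dim\mathcal A\le C((1+\alpha^{-2})G)^{3/2}$, and a separate bound for very small $\alpha$.

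*Lower bounds.* For $\alpha=0$ the known constructions use Kolmogorov flows [BV, Liu] or, in two dimensions, arrays of small vortices [KISZ]. They change the domain or shrink the scale of the force as $G\to\infty$. On $\mathbb T^3$ this gives order $G$: a force acting directly at scale $\ell$ produces $\ell^{-3}$ unstable modes, but costs $G\asymp\ell^{-3}$. I know of no power-law lower bound for a fixed smooth force on a fixed domain.

For $\alpha>0$, the authors of [IKZ] state that no lower bounds are known. They expect the available method to leave a gap between $G$ and $G^{3/2}$.

### New results

Eigenvalues are counted with algebraic multiplicity. We write $\dim_H$ and $\dim_F$ for Hausdorff and fractal dimension.

**Theorem 1 (Navier–Stokes).** Let $\alpha=0$. There are a force $f\in C^\infty(\mathbb T^3)$ and constants $c,C,\nu_0>0$ such that for every $0<\nu<\nu_0$ we have $\ell\asymp\nu\asymp G^{-1/2}$, and the following hold.

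**(a)** Equation (1) has a smooth steady solution whose linearization has at least $c\ell^{-3}$ eigenvalues with real part greater than $c(\varepsilon/\nu)^{1/2}$. It has at most $C\ell^{-3}$ eigenvalues with nonnegative real part.

**(b)** The set $\mathcal A$ contains a $C^1$ manifold of dimension at least $c\ell^{-3}$. In particular $\dim_H\mathcal A\ge cG^{3/2}$.

**(c)** There are two distinct complete trajectories whose Fourier coefficients with $|n|<c/\ell$ agree for all times.

**Theorem 2 (Navier–Stokes–Voigt).**

**(i)** For all $\alpha,\nu>0$ and $f\in L^2$, with an absolute constant $C$,
$$\dim_F\mathcal A\le C\big(1+\ell^{-3}+\alpha^{-3/5}\ell^{-12/5}\big).$$

**(ii)** There are a trigonometric polynomial $f$ and constants $c,C,C_0,\nu_0>0$ such that for all $0<\nu<\nu_0$ and all $\alpha\ge C_0\ell$,
$$c\,\ell^{-3}\le\dim_H\mathcal A\le\dim_F\mathcal A\le C\ell^{-3},\qquad \ell^{-3}\asymp G^{3/2}.$$
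Conclusion (c) of Theorem 1 also holds.

In (ii), $\ell\asymp\nu$ does not depend on $\alpha$, so every fixed $\alpha>0$ is covered as $\nu\to0$. Thus $3/2$ is the sharp Grashof exponent for the periodic Voigt model. Theorem 1 shows that a fixed large-scale force attains the order of the Ruelle–Lieb bound.

These theorems concern the global attractor, and make no claim about the statistics of typical solutions. Our steady states have Reynolds number $\asymp G$ and no anomalous dissipation. We do not bound the Navier–Stokes weak attractor from above, and we prove no lower bound for $0<\alpha<C_0\ell$.

### Method and tools

Geometric optics produces many growing wave packets. Since the linearized operator is far from normal, this alone gives no eigenvalues. We obtain the eigenvalues from traces.

For Theorem 1 we build a steady Euler flow with an open set of trajectories that have *the same period* and are elliptically unstable. The trace of the linearized semigroup is then too large to come from stable eigenvalues. For Theorem 2 we use the dispersion of the Voigt term to trap waves at points of hyperbolic strain. Similar uses of traces occur in the theory of resonances and of damped waves [SZ, Sj].

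We write $S_p$ for the Schatten classes and use two facts about the eigenvalues $z_j$ of a compact operator $Z$ [Si]:

- Weyl's inequality: $\sum|z_j|^p\le\|Z\|_{S_p}^p$.
- Lidskii's theorem: $\sum z_j=\operatorname{Tr}Z$ if $Z\in S_1$.

Section 5 also uses standard semiclassical calculus and defect measures [Zw, GMMP].

## 2. From eigenvalues to the attractor

Let $U\ne0$ be a smooth, mean-zero, steady Euler flow independent of $x_3$. Set
$$f=-\Delta U,\qquad h=\nu,\qquad A=(\partial_jU_i)_{i,j}.$$
Then $U/\nu$ is a steady solution of (1) for all $\nu$ and $\alpha$. It attains equality in the first inequality of (2). Hence
$$\varepsilon=\|\nabla U\|^2/\nu,\qquad \ell=h\,\|\nabla U\|^{-1/2},\qquad G=h^{-2}\|f\|. \tag{3}$$

Let $Q=\nabla\Delta^{-1}\operatorname{div}$ and $P=I-Q$. The linearization at $U/\nu$ is $\nu^{-1}L$, where
$$L=(1-\alpha^2\Delta)^{-1}\big(h^2\Delta-P(U\cdot\nabla+A)\big)$$
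acts on mean-zero divergence-free fields. For such fields $\operatorname{div}(U\cdot\nabla w)=\operatorname{div}(Aw)$, so
$$P(U\cdot\nabla+A)w=U\cdot\nabla w+(I-2Q)Aw. \tag{4}$$
The operator $L$ preserves each *sector* $k\in\mathbb Z$, consisting of the fields $w(x_1,x_2)e^{ikx_3}$.

**Lemma 3.** If $L$ has $N$ eigenvalues with positive real part, then $\mathcal A$ contains a $C^1$ manifold of dimension $N$. If one of them occurs in a sector $k\neq0$, then two distinct complete trajectories have the same Fourier coefficients for $|n|<|k|$ at all times.

*Proof.* For $\alpha=0$, equation (1) is a semilinear parabolic equation in $H^1$, and $L$ is sectorial with compact resolvent. For $\alpha>0$, it is a smooth ODE in $H^1$, and $L+h^2/\alpha^2$ is compact. In both cases the spectrum in the open right half-plane consists of finitely many eigenvalues.

The strong unstable manifold theorem [BV] gives an $N$-dimensional manifold, tangent to the corresponding real spectral subspace, consisting of solutions that tend to $U/\nu$ as $t\to-\infty$. Continue these forward in time, as Leray–Hopf solutions if $\alpha=0$. They become complete trajectories.

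For the second claim, apply this argument to fields of period $2\pi/|k|$ in $x_3$. The tangent space contains a field depending on $x_3$. So there is a complete trajectory $u$ of this period with $u(0)$ depending on $x_3$. A suitable $x_3$-translate of $u$ is a different complete trajectory. The two have equal coefficients when $n_3=0$, and both have zero coefficients when $0<|n_3|<|k|$. ∎

## 3. Counting Navier–Stokes eigenvalues by a trace formula

In this section $\alpha=0$, $0<h\le1$, and $M(t)=e^{tL}$ acts in $L^2$. The nonzero eigenvalues of $M(t)$ are the numbers $e^{t\mu}$, where $\mu$ runs over the eigenvalues of $L$. The energy estimate gives $\operatorname{Re}\mu\le\|A\|_\infty$.

**Lemma 4.** For $t>0$ we have $\|(1-h^2\Delta)^2M(t)\|\le C_t$. Consequently $\|M(t)\|_{S_1}\le C_th^{-3}$, and the restriction of $M(t)$ to any sector has trace norm at most $C_th^{-2}$.

*Proof.* Let $w_t=Lw$ and $E_j=h^{2j}\|\nabla^jw\|^2$. Differentiate the equation and use that $U\cdot\nabla$ is skew-symmetric. This gives
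$$E_j'+2E_{j+1}\le C\sum_{i\le j}E_i .$$
Hence $F=\sum_{j=0}^4t^jE_j/j!$ satisfies $F'\le CF$ on bounded time intervals, uniformly in $h$. This proves the first bound. The others follow by summing $(1+h^2|n|^2)^{-2}$ over $\mathbb Z^3$, or over a plane $n_3=k$. ∎

Let $\Phi_t$ be the flow of $U$. Along $\Phi_t(x)$ consider the equations of geometric optics [FV, LH, SF]:
$$K'=-A^{T}K,\quad K(0)=\xi\neq0,\qquad b'=-Ab+2\frac{K\cdot Ab}{|K|^2}K. \tag{5}$$
Here $K(t)=D\Phi_t(x)^{-T}\xi$, and $b\cdot K$ is conserved. Let $B_t(x,\xi):\xi^\perp\to K(t)^\perp$ be the solution map for $b$. Let $\Pi_\xi$ be the orthogonal projection onto $\xi^\perp$, and put
$$d_t(x,\xi)=\int_0^t|K|^2ds,\qquad g_t=e^{-d_t}\operatorname{tr}(\Pi_\xi B_t).$$
As functions of $\xi$, $B_t$ is homogeneous of degree $0$ and $d_t$ of degree $2$. In particular $|g_t|\le C_te^{-c_t|\xi|^2}$.

**Proposition 5.** For each fixed $t>0$,
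$$\lim_{h\to0}h^3\operatorname{Tr}M(t)=\int_{\{x:\,\Phi_t(x)=x\}}\int_{\mathbb R^3}g_t(x,\xi)\,d\xi\,dx .$$

*Proof.* Take $\chi\in C_c^\infty(\mathbb R^3\setminus0)$ with $0\le\chi\le1$. Let $n\in\mathbb Z^3$ with $\xi=hn\in\operatorname{supp}\chi$, and let $b_0\perp\xi$ be a real unit vector. Define
$$S(t,y)=\xi\cdot\Phi_{-t}(y),\qquad a(t,\Phi_tx)=e^{-d_t}B_tb_0 .$$
The function $e^{iS/h}$ is well defined on the torus, and $\nabla S=K\neq0$. We claim that, uniformly in $n$ and $b_0$,
$$M(t)(b_0e^{in\cdot x})=ae^{iS/h}+O_{L^2}(h). \tag{6}$$

Any smooth amplitude $v$ can be written as $\phi K+K\times\tilde v$, with $\phi=K\cdot v/|K|^2$. Then
$$ve^{iS/h}=-ih\nabla(\phi e^{iS/h})-ih\operatorname{curl}(\tilde ve^{iS/h})+O(h),$$
so $Q(ve^{iS/h})=\phi Ke^{iS/h}+O_{L^2}(h)$. By (5), $ae^{iS/h}$ therefore solves
$$w_t=h^2\Delta w-U\cdot\nabla w-(I-2Q)Aw$$
up to $O_{L^2}(h)$. By (4), the true solution solves this equation exactly. Since $I-2Q$ is unitary, the equation has an $L^2$ energy estimate on all vector fields, uniform in $h$. This proves (6).

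Compute the trace in the Fourier basis, with two polarizations for each $n$. By (6), the part of $h^3\operatorname{Tr}M(t)$ weighted by $\chi(hn)$ is
$$\int_{\mathbb T^3}h^3\sum_n\chi(hn)g_t(x,hn)e^{in\cdot(x-\Phi_tx)}\,dx+O(h).$$
The integrand is uniformly bounded. If $\Phi_tx=x$, it is a Riemann sum converging to $\int\chi g_t\,d\xi$. Otherwise it tends to zero, by one summation by parts. So dominated convergence applies.

By Lemma 4, the part weighted by $1-\chi(hn)$ has absolute value with limit superior at most
$$C_t\int(1-\chi)(1+|\xi|^2)^{-2}d\xi .$$
Now let $\chi\uparrow1$. ∎

**Proposition 6.** Suppose there are $T>0$ and an open set $O\subset\mathbb T^3$ such that:

1. $\Phi_T$ is the identity on $O$, and for each integer $j\ge1$ the fixed points of $\Phi_{jT}$ outside $O$ form a null set;
2. $|\operatorname{tr}B_T(x_0,\xi_0)|>2$ for some $x_0\in O$ and $\xi_0\ne0$.

Then there are $s,c,C>0$ such that, for small $h$, the operator $L$ has at least $ch^{-3}$ eigenvalues with $\operatorname{Re}\mu>s$, and at most $Ch^{-3}$ with $\operatorname{Re}\mu\ge0$. Some sector with $|k|\ge c/h$ contains an unstable eigenvalue.

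*Proof.* On $O$ we have $D\Phi_T=I$, so $K$ is $T$-periodic. Thus $B_{jT}=B_T^j$ and $d_{jT}=jd_T$.

The coefficient matrix of the equation for $b$ in (5) has trace $-(\log|K|^2)'$, so its period map has determinant one. That map preserves $b\cdot\xi$. Hence its restriction $B_T$ to $\xi^\perp$ lies in $SL(2,\mathbb R)$. In particular
$$\operatorname{tr}B_T^{2j}=(\operatorname{tr}B_T^j)^2-2\ge-2 .$$

Shrinking $\xi_0$ leaves $B_T$ unchanged and makes $d_T$ small. So there are $\gamma>0$ and a nonempty open set of $(x,\xi)$ on which $d_T\le\gamma$ and $B_T$ has a real eigenvalue of modulus at least $e^{2\gamma}$. Proposition 5 gives
$$\lim_{h\to0}h^3\operatorname{Tr}M(2jT)\ge c_1e^{2j\gamma}-C_1, \tag{7}$$
with $c_1,C_1>0$ independent of $j$.

Weyl's inequality and Lemma 4 give $\sum_\mu|e^{\mu}|\le C_2h^{-3}$. This proves the upper bound on the count.

Put $s=\gamma/(2T)$, and let $N$ be the number of eigenvalues with $\operatorname{Re}\mu>s$. For $t=2jT\ge1$, Lidskii's theorem gives
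$$|\operatorname{Tr}M(t)|\le Ne^{t\|A\|_\infty}+e^{s(t-1)}\sum_\mu|e^\mu|\le Ne^{t\|A\|_\infty}+C_2e^{j\gamma}h^{-3}.$$
Fix $j$ so large that $c_1e^{2j\gamma}>C_1+C_2e^{j\gamma}+1$. Comparison with (7) gives $N\ge ch^{-3}$ for all small $h$.

By Lemma 4 and Weyl's inequality, each sector contains at most $Ch^{-2}$ unstable eigenvalues. This proves the last claim. ∎

## 4. An unstable isochronous vortex

We construct a planar steady flow $U=(\nabla^\perp\psi,0)$ satisfying the hypotheses of Proposition 6. Here $(a_1,a_2)^\perp=(-a_2,a_1)$. In this section $c$ denotes a level of the stream function.

### 4.1. Two computations on a closed streamline

Let $x(t)$ be a regular closed streamline of a planar steady Euler flow, lying in $\{\psi=c\}$. Let $T(c)$ be its period. The vorticity $\omega=\Delta\psi$ is constant on it. Put $\zeta(t)=\nabla\psi(x(t))$, let $\varphi(t)$ be the argument of $\zeta$, and define
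$$I=\int_0^T|\zeta|^{-2}dt,\qquad \omega_*=\frac2I\int_0^T\varphi'|\zeta|^{-2}dt .$$
Then
$$T'(c)=I\,(\omega_*-\omega). \tag{8}$$
Indeed, the area element is $dt\,dc$, and the field $X=\nabla\psi/|\nabla\psi|^2$ carries level curves to level curves. Hence $T'=\int_0^T\operatorname{div}X\,dt$. If $\tau$ is the unit tangent, then $\varphi'=D^2\psi(\tau,\tau)$ and $\operatorname{div}X=(2\varphi'-\omega)|\zeta|^{-2}$. This gives (8).

Next we reduce (5) to two equations, as in [BHL]. For any constant $\kappa\neq0$, the vector $K=(\zeta,\kappa)$ is a periodic solution of the first equation in (5). For $b=(\bar b,b_3)\perp K$, put
$$a=\zeta\cdot \bar b=-\kappa b_3,\qquad q=\zeta^\perp\cdot \bar b .$$
In the plane we have $(\zeta^\perp)'=A\zeta^\perp$ and $(A-A^T)v=\omega v^\perp$. Therefore
$$q'=-\omega a,\qquad a'=\frac{2\kappa^2}{|K|^2}\,\zeta'\cdot \bar b=\frac{2\kappa^2}{|K|^2}\Big(\frac{|\zeta|'}{|\zeta|}a+\varphi'q\Big).$$
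With $r=a|K|^2/|\zeta|^2$ this becomes
$$r'=\frac{2\kappa^2\varphi'}{|\zeta|^2}\,q,\qquad q'=-\frac{\omega|\zeta|^2}{|\zeta|^2+\kappa^2}\,r. \tag{9}$$
The period map of (9) is conjugate to $B_T$.

Call the streamline *resonant* if, for some $\kappa\ne0$, the period map of (9) **with $\omega$ replaced by $\omega_*$** has trace of modulus greater than $2$. This property depends only on the periodic curve $\zeta(\cdot)$. It is unchanged by rescaling time, by dilating $\zeta$, and by orthogonal transformations of $\zeta$. After the period is normalized, it is an open condition on $\zeta$ in $C^1$.

**Lemma 7.** For a large integer $N$, let $\psi_0=\sin(Nx_1)\sin((N+1)x_2)$. In the cell $R=(0,\frac\pi N)\times(0,\frac\pi{N+1})$ there is a resonant streamline $\{\psi_0=c_0\}$ at which the period function satisfies $T_0'(c_0)\neq0$.

*Proof.* As $c\uparrow1$ the streamlines shrink to an elliptic point. Up to the transformations just listed, $\zeta$ converges in $C^1$ to
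$$(\sqrt{1+\sigma}\cos t,\ \sqrt{1-\sigma}\sin t),\qquad\sigma=\frac{(N+1)^2-N^2}{(N+1)^2+N^2}.$$
We check that this curve is resonant for small $\sigma>0$. This is the classical elliptical instability [Ba, Wa].

For this curve $|\zeta|^2=1+\sigma\cos2t$, $\varphi'=\sqrt{1-\sigma^2}\,|\zeta|^{-2}$, and $\omega_*=2+O(\sigma^2)$. Take $\kappa^2=1/3$. Up to coefficients of size $O(\sigma^2)$, system (9) reads
$$r'=\tfrac23(1-2\sigma\cos2t)\,q,\qquad q'=-\tfrac32(1+\tfrac\sigma4\cos2t)\,r.$$
So $z=e^{it}(r+\frac{2i}3q)$ satisfies
$$z'=\tfrac{i\sigma}8\cos2t\,(7z-9e^{2it}\bar z)+O(\sigma^2|z|).$$
The period map is $z\mapsto z-\frac{9\pi i\sigma}8\bar z+O(\sigma^2|z|)$. Its eigenvalues $1\pm\frac{9\pi}8\sigma+O(\sigma^2)$ are real and distinct, and their product is one. Hence its trace exceeds $2$.

Fix $N$ large. All streamlines with $c$ near $1$ are then resonant. The function $T_0$ is analytic on $(0,1)$ and tends to infinity as $c\to0$. So $T_0'$ has only isolated zeros, and $c_0$ can be chosen to avoid them. ∎

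### 4.2. Making the period constant

By (8), we need $\omega=\omega_*$ on a band of streamlines. We achieve this by changing the vorticity by a bounded amount on a very thin band. Related deformations of steady flows appear in [CS, CDG].

**Proposition 8.** There is a smooth planar steady Euler flow on the torus satisfying the hypotheses of Proposition 6.

*Proof.* We work with functions on $\mathbb T^2$ that are odd under reflection in the sides of the cells. All constructions are made in $R$ and extended by reflection. Let $\lambda_0=N^2+(N+1)^2$. In this class the kernel of $\Delta+\lambda_0$ is spanned by $\psi_0$.

**Step 1: a change of unknown.** Fix a closed interval $J\subset(0,1)$, with $c_0$ in its interior, on which $T_0'\neq0$. On $\{0<\psi_0<1\}\cap R$ use coordinates $(\theta,c)$. Here $c=\psi_0$, and $\theta\in\mathbb R/\mathbb Z$ is normalized travel time. Then
$$Y:=\nabla^\perp\psi_0\cdot\nabla=T_0(c)^{-1}\partial_\theta .$$
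Choose $\chi(c)\in C_c^\infty(0,1)$ equal to $1$ near $J$. For $v$ small in $C^1$, define a diffeomorphism $\gamma_v$ and a function $\psi_v$ by
$$\gamma_v(\theta,c)=(\theta,\,c-\chi v),\qquad \psi_v\circ\gamma_v=\psi_0+(1-\chi)v .$$
Off the support of $\chi$, the map $\gamma_v$ is the identity. Set
$$\mathcal N(v,\lambda)=(\Delta\psi_v+\lambda\psi_v)\circ\gamma_v=a^{ij}(x,v,\nabla v)\,\partial_{ij}v+a^0(x,v,\nabla v,\lambda).$$
The coefficients are smooth, and the operator is elliptic for small $v$. The first variation of $\psi_v$ at $v=0$ is $v$. Since $(\Delta+\lambda_0)\psi_0=0$, it follows that
$$\mathcal N(0,\lambda_0)=0,\qquad D\mathcal N(0,\lambda_0)(v,\dot\lambda)=(\Delta+\lambda_0)v+\dot\lambda\psi_0 .$$

Use the spaces
$$\mathcal X=\{v\perp\psi_0:\ v,\,Yv\in W^{2,4}\},\qquad \mathcal Z=\{F:\ F,\,YF\in L^4\}.$$
Since $W^{1,4}\subset C^0$, the functions $v$ and $\nabla v$ lie in the Banach algebra $\{\phi:\phi,Y\phi\in C^0\}$. This algebra acts on $\mathcal Z$ by multiplication, and $\partial_{ij}v$ and $Y\partial_{ij}v$ lie in $L^4$. So $\mathcal N:\mathcal X\times\mathbb R\to\mathcal Z$ is smooth near $(0,\lambda_0)$.

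Its derivative there is an isomorphism. This follows from $L^4$ elliptic theory, because the commutator $[\Delta,Y]$ has order two.

For $g\in L^4(J)$, extended by zero, the function $g(\psi_0)$ is annihilated by $Y$. Hence it belongs to $\mathcal Z$, with norm comparable to $\|g\|_{L^4}$. The implicit function theorem gives a smooth map $g\mapsto(v,\lambda)$, defined on a small ball of $L^4(J)$, such that
$$\mathcal N(v,\lambda)=g(\psi_0). \tag{10}$$
For $c\in J$, the curves $\Gamma_c=\gamma_v(\{\psi_0=c\})$ are regular level curves of $\psi=\psi_v$. On them $\Delta\psi=-\lambda c+g(c)$. Elsewhere in $R$ we have $\Delta\psi=-\lambda\psi$.

**Step 2: a fixed point.** Parametrize $\Gamma_c$ by $\theta$. Then $\zeta$ and $dt/d\theta$ are smooth functions of $(\theta,c,v,\nabla v)$, and $\varphi'dt=\partial_\theta\varphi\,d\theta$. So $\omega_*(c)$ is a quotient of $\theta$-integrals of smooth functions of
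$$(\theta,\ c,\ v,\ \nabla v,\ \nabla\partial_\theta v). \tag{11}$$
The derivative $\partial_c^2v$ does not occur, and the norm of $\mathcal X$ controls the quantities (11) uniformly. Hence
$$\Psi[g](c):=\omega_*(c)+\lambda c$$
defines a bounded Lipschitz map from a small closed ball of $L^4(J)$ into $C(J)$. By (8), $\Psi[0]=T_0'/I$ has no zero in $J$.

Take $\eta\in C_c^\infty(-2,2)$ with $0\le\eta\le1$ and $\{\eta=1\}=[-1,1]$. Put $\eta_\delta(c)=\eta((c-c_0)/\delta)$. Since $\|\eta_\delta\|_{L^4}=O(\delta^{1/4})$, the map $g\mapsto\eta_\delta\Psi[g]$ is a contraction of the ball for small $\delta$. Let
$$g=\eta_\delta\Psi[g] \tag{12}$$
be its fixed point. As $\delta\to0$, we have $g\to0$ in $L^4$, $v\to0$ in $\mathcal X$, and $\Psi[g]\to\Psi[0]$ uniformly.

**Step 3: smoothness.** Work in the open annulus $c\in\operatorname{int}J$. Suppose that $v,\partial_\theta v\in W^{j,4}_{\rm loc}$, which holds for $j=2$.

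The quantities (11) then lie in the algebra $W^{j-1,4}_{\rm loc}$. By (12), so does $g$. Solving (10) for $\partial_c^2v$ gives $v\in W^{j+1,4}_{\rm loc}$.

Next, differentiate (10) in $\theta$. This removes $g$ and gives $a^{il}\partial_{il}(\partial_\theta v)\in W^{j-1,4}_{\rm loc}$, with coefficients in $W^{j,4}_{\rm loc}\subset C^{j-1}$. Interior regularity [GT, Theorem 9.19] gives $\partial_\theta v\in W^{j+1,4}_{\rm loc}$.

By induction $v$ is smooth in the annulus, and $\psi$ is smooth in its image. Outside the closed band $\bigcup_{|c-c_0|\le2\delta}\Gamma_c$ and its reflections, $\psi$ solves $\Delta\psi+\lambda\psi=0$ and is analytic. Thus $\psi\in C^\infty(\mathbb T^2)$. Locally $\Delta\psi$ is a function of $\psi$, so $U=(\nabla^\perp\psi,0)$ is a steady Euler flow.

**Step 4: the hypotheses.** By (8) and (12),
$$T'=I\,(\Psi[g]-g)=I\,(1-\eta_\delta)\Psi[g]\quad\text{on }J .$$
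For small $\delta$, the period therefore has a constant value $T$ for $|c-c_0|\le\delta$, and has nonzero derivative elsewhere in $J$. Let $O$ be the union of the curves $\Gamma_c$ with $|c-c_0|<\delta$ and their reflections, times the $x_3$-circle. Then $\Phi_T$ is the identity on $O$.

Fix $t>0$. Among the remaining $c\in J$, only finitely many satisfy $t/T(c)\in\mathbb N$. The complement in $R$ of the closed band $|c-c_0|\le2\delta$ has two components, both invariant. On each, $\Phi_t$ is analytic. It is not the identity there, because each component contains an interval of streamlines with nonconstant period. So its fixed points there form a null set. This proves hypothesis 1.

As $\delta\to0$, the quantities (11) converge uniformly. Hence the curve $\zeta$ on $\Gamma_{c_0}$ converges in $C^1$ to that of $\psi_0$, and $\Gamma_{c_0}$ is resonant for small $\delta$. On this streamline $\omega=\omega_*$, so (9) gives hypothesis 2. Fix such a $\delta$. ∎

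**Proof of Theorem 1.** Take $U$ from Proposition 8 and $f=-\Delta U$. The linearization is $\nu^{-1}L$, and $(\varepsilon/\nu)^{1/2}=\|\nabla U\|/\nu$. Thus (3) and Proposition 6 give (a). Lemma 3 gives (b) and (c). ∎

## 5. The Voigt lower bound

### 5.1. The flow and the reduced operator

Write $y=(x_1,x_2)$, and let
$$\psi=\cos(x_1+2x_2+1)+\cos(2x_1+x_2)+\cos(2x_1-x_2),$$
$$U=(V,W)=\big(a\nabla^\perp\psi,\ \tfrac32-\psi^2\big).$$
The small constant $a>0$ is fixed below. Since $-\Delta\psi=5\psi$ and $V\cdot\nabla W=0$, this is a steady Euler flow. It has mean zero, and $f=-\Delta U$ is a trigonometric polynomial.

The Hessian $D^2\psi$ never vanishes. Indeed, the three wave vectors are pairwise nonparallel, so $D^2\psi=0$ would force all three cosines to vanish. If the last two vanish, then
$$4(x_1+2x_2)=5(2x_1+x_2)-3(2x_1-x_2)\in\pi\mathbb Z,$$
and the first does not. On $\{\psi=0\}$ the Hessian is also traceless. Therefore
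$$\det D^2\psi\le-c<0\quad\text{on a neighbourhood of }\{\psi=0\}. \tag{13}$$

Consider a sector $k>0$ with $\alpha k\ge1$. We use $1/k$ as the semiclassical parameter on $\mathbb T^2$, so that $\xi\in\mathbb R^2$ corresponds to $-i\nabla_y/k$. Put
$$K=(\xi,1),\qquad\theta=\frac{\alpha^2k^2}{1+\alpha^2k^2}\in[\tfrac12,1],\qquad m=(1+\theta|\xi|^2)^{-1/2},$$
$$\beta=h^2k^2,\qquad\beta'=\beta(\theta^{-1}-1)\in[0,\beta].$$
We also write $m$ for the corresponding Fourier multiplier, which maps $L^2$ onto $H^1$. The projection $P$ has the smooth symbol $\Pi_K$.

In this sector $1-\alpha^2\Delta=(1+\alpha^2k^2)m^{-2}$ and $h^2\Delta m^2=\beta'm^2-\beta/\theta$. Hence, on divergence-free fields,
$$(1+\alpha^2k^2)\,m^{-1}Lm=\mathcal T-\beta/\theta,\qquad \mathcal T=Pm(\beta'-U\cdot\nabla-A)mP. \tag{14}$$
We regard $\mathcal T$ as a compact operator on $L^2(\mathbb T^2;\mathbb C^3)$. Its nonzero eigenvalues come from divergence-free fields. Write
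$$\mathcal T=-ik\mathcal H+\mathcal S,\qquad\mathcal H=P\mathcal H_0P,\qquad \mathcal H_0=\tfrac1{ik}\,m(U\cdot\nabla)m,\qquad\mathcal S=Pm(\beta'-A)mP.$$
The operator $\mathcal H_0$ is scalar, self-adjoint and of order $-1$. Its principal symbol is
$$H(y,\xi)=m^2\,U\cdot K=\frac{V\cdot\xi+W}{1+\theta|\xi|^2}.$$
By (4), on divergence-free fields we also have
$$\mathcal T=-ik\mathcal H_0+\mathcal S_0,\qquad\mathcal S_0=m\big(\beta'-(I-2Q)A\big)m. \tag{15}$$

Let $E=\max H$, and let $\mathcal M=\{H=E\}$. Evaluating $H$ where $\psi=0$ and $\xi=0$ shows that $E\ge3/2$. Since $H\to0$ as $|\xi|\to\infty$, the set $\mathcal M$ is compact.

We have $H\le W_++|V|$. So for small $a$, every point of $\mathcal M$ satisfies $\psi^2\le a\|\nabla\psi\|_\infty$. Fix $a$ so small that (13) applies at these points, for every $\theta\in[\frac12,1]$. At such a point, $A$ has eigenvalues $0$ and $\pm\lambda$, where $\lambda=a(-\det D^2\psi)^{1/2}$.

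On $\mathcal M$ we also have $\frac32\le H\le\sqrt2\|U\|_\infty m$. So there is $\gamma>0$, independent of $\theta$, such that $m^2\lambda\ge3\gamma$ on $\mathcal M$.

Finally, $dH=0$ on $\mathcal M$, which gives $A^TK=0$. Thus $A$ maps into $K^\perp$, and its eigenvalues on $K^\perp$ are $\pm\lambda$. The principal symbol of $\mathcal S_0$ on $\mathcal M$ is $s_0=m^2(\beta'-A)$. If $\beta\le\gamma/2$, we conclude that
$$\text{on }\mathcal M,\quad s_0|_{K^\perp}\text{ has two real eigenvalues, both outside }[-\gamma,\gamma]. \tag{16}$$

### 5.2. Counting in one sector

**Proposition 9.** There are $c,k_0>0$ such that, for all $k\ge k_0$, $\theta\in[\frac12,1]$ and $\beta\in[0,\gamma/2]$, the operator $\mathcal T$ has at least $ck^2$ eigenvalues with real part greater than $\gamma$.

*Proof.* Suppose not. Then there is a sequence $k\to\infty$ along which the count is $o(k^2)$ and the parameters $\theta,\beta$ converge. Below, all symbols, as well as $E$ and $\mathcal M$, refer to the limiting parameters.

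Write the nonzero eigenvalues of $\mathcal T$ as $s_j-ik\tau_j$, $j\ge1$, with $s_j,\tau_j$ real. Both $s_j$ and $\tau_j$ are uniformly bounded, because $\mathcal H$ is self-adjoint and $\mathcal H,\mathcal S$ are uniformly bounded.

**Step 1: a gap.** *There is $\eta\in(0,1)$ such that, for large $k$, no eigenvalue has $\tau_j\ge E-\eta$ and $|s_j|\le\gamma$.*

Otherwise, along a subsequence, there are normalized divergence-free eigenvectors $w$ with eigenvalues $s-ik\tau$, where $s\to s_*\in[-\gamma,\gamma]$ and $\tau\to\tau_*\ge E$. By (15),
$$(\mathcal H_0-\tau)w=O(1/k).$$
Since $\mathcal H_0$ has order $-1$ and $\tau_*>0$, no mass of $w$ escapes to $|\xi|=\infty$.

A further subsequence therefore has a nonnegative matrix-valued semiclassical measure $\rho$ of total trace one. It is supported in $\{H=\tau_*\}$. So $\tau_*=E$, and the support lies in $\mathcal M$. Let $R$ be the density of $\rho$ with respect to $\operatorname{tr}\rho$. Since $Qw=0$, the range of $R$ lies in $K^\perp$.

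Let $F$ be a compactly supported smooth matrix symbol, with quantization $\hat F$. By (15),
$$2s\langle\hat Fw,w\rangle=\big\langle\big(ik[\mathcal H_0,\hat F]+\hat F\mathcal S_0+\mathcal S_0^*\hat F\big)w,w\big\rangle .$$
Since $\mathcal H_0$ is scalar, the commutator term has principal symbol $\{H,F\}$. This vanishes on $\mathcal M$. Passing to the limit gives
$$(s_0-s_*)R+R(s_0-s_*)^*=0$$
almost everywhere. At such a point, $e^{t(s_0-s_*)}R^{1/2}$ has Hilbert–Schmidt norm one for all $t\in\mathbb R$. But by (16), no nonzero vector in $K^\perp$ has an orbit that is bounded in both time directions. This contradiction proves the gap.

**Step 2: the mean of the real parts.** The operator $Z=i\mathcal T/k=\mathcal H+i\mathcal S/k$ has eigenvalues $z_j=\tau_j+is_j/k$. Since $\|m\|_{S_4}^4\le Ck^2$, we have
$$\|\mathcal H\|_{S_4}^4+\|\mathcal S\|_{S_4}^4\le Ck^2,\qquad\sum_j|z_j|^4\le Ck^2 .$$
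For each fixed integer $n\ge6$, expanding the powers gives
$$\operatorname{Tr}Z^n=\operatorname{Tr}\mathcal H^n+\frac{in}k\operatorname{Tr}(\mathcal H^{n-1}\mathcal S)+O(1),$$
$$\sum_jz_j^n=\sum_j\tau_j^n+\frac{in}k\sum_j\tau_j^{n-1}s_j+O(1).$$
The left sides are equal by Lidskii's theorem. Comparing real and imaginary parts, we get for every $n\ge6$
$$\sum_j\tau_j^n=\operatorname{Tr}\mathcal H^n+O(k),\qquad\sum_j\tau_j^ns_j=\operatorname{Re}\operatorname{Tr}(\mathcal H^n\mathcal S)+O(k).$$

For a semiclassical operator on $\mathbb T^2$ of order less than $-2$, the trace divided by $k^2$ converges to the integral of the matrix trace of its principal symbol. Also $\operatorname{tr}(\Pi_KA)=-K\cdot AK/|K|^2$. Therefore, for $\phi(\tau)=\tau^n$ with $n\ge6$,
$$\frac1{k^2}\sum_j\phi(\tau_j)(s_j+\gamma)\longrightarrow\iint\phi(H)\Big(2\gamma+2\beta'm^2+m^2\frac{K\cdot AK}{|K|^2}\Big)dy\,d\xi. \tag{17}$$
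This extends to every continuous $\phi$ vanishing near $0$. To see this, approximate $\phi(\tau)/\tau^6$ uniformly by polynomials, and use $\sum\tau_j^6\le Ck^2$ and $H\in L^6$.

**Step 3: conclusion.** Take $\phi\ge0$ with $\phi(E)>0$, supported in a small subinterval of $(E-\eta,E+\eta)$. Since $K\cdot AK=0$ on $\mathcal M$, the limit in (17) is positive once the support is small enough.

By Step 1, each term with $\phi(\tau_j)\ne0$ has either $s_j<-\gamma$ or $s_j>\gamma$. Terms of the first kind are negative. Terms of the second kind are uniformly bounded, and by assumption there are $o(k^2)$ of them. So the limit is at most zero, a contradiction. ∎

**Proof of the lower bound in Theorem 2(ii).** Consider the integers $k$ with
$$\sqrt{\gamma/8}\le hk\le\sqrt{\gamma/2}.$$
For small $h$ there are at least $c/h$ of them, and all exceed $k_0$. By (3), we can choose $C_0$ so that $\alpha\ge C_0\ell$ implies $\alpha k\ge1$ for all of them.

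In these sectors $\beta/\theta\le\gamma$. By (14) and Proposition 9, each contains at least $ch^{-2}$ unstable eigenvalues of $L$. The total is at least $ch^{-3}$. Lemma 3 gives the dimension bound and conclusion (c). ∎

## 6. The Voigt upper bound

Give the phase space the inner product $(u,v)+\alpha^2(\nabla u,\nabla v)$. The semigroup is smooth. We use the volume contraction theorem [CFT, CI]: $\dim_F\mathcal A\le N$ provided that the maximal trace of the linearized generator on $N$-dimensional subspaces has negative long-time average, uniformly on $\mathcal A$.

Let $\phi_1,\dots,\phi_N$ be orthonormal. Put $\rho=\sum|\phi_j|^2$ and $D=\sum\|\nabla\phi_j\|^2$. The trace on their span is
$$\operatorname{Tr}_N=-\nu D-\sum_j(\phi_j\cdot\nabla u,\phi_j)\le-\nu D+\|\nabla u\|\,\|\rho\| . \tag{18}$$

We estimate $\rho$ by Rumin's method [Rum]. Let $P_e$ be the Fourier projection onto $0<|n|^2\le e$. Bessel's inequality gives
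$$\sum_j|P_e\phi_j(x)|^2\le C\sum_{0<|n|^2\le e}\frac1{1+\alpha^2|n|^2}\le C\min(e^{3/2},\,\alpha^{-2}e^{1/2}).$$
Hence $\sum_j|(I-P_e)\phi_j(x)|^2\ge\rho(x)/4$ whenever $e\le c\max(\rho(x)^{2/3},\alpha^4\rho(x)^2)$. It follows that
$$D=\int_0^\infty\sum_j\|(I-P_e)\phi_j\|^2de\ge c\int(\rho^{5/3}+\alpha^4\rho^3)\,dx .$$

This has two consequences. First, $\alpha\rho^2\le\rho^{5/3}+\alpha^4\rho^3$ and $\|\rho\|\le\|\rho\|_{L^3}$, so
$$\|\rho\|\le C\min(\alpha^{-1/2}D^{1/2},\ \alpha^{-4/3}D^{1/3}).$$
Second, $N=\int\rho+\alpha^2D\le CD^{3/5}+\alpha^2D$, so
$$D\ge c\min(N^{5/3},\ \alpha^{-2}N).$$

Put $X=\|\nabla u\|^2/\nu^2$. Young's inequality in (18) gives
$$\operatorname{Tr}_N\le-\tfrac\nu2D+C\nu\min(\alpha^{-1}X,\ \alpha^{-2}X^{3/4}).$$
The last expression is concave and increasing in $X$. The long-time average of $X$ is at most $\ell^{-4}$, uniformly on $\mathcal A$. So the averaged trace is at most
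$$-c\nu\min(N^{5/3},\ \alpha^{-2}N)+C\nu\min(\alpha^{-1}\ell^{-4},\ \alpha^{-2}\ell^{-3}).$$
This is negative once $N^{5/3}>C'\alpha^{-1}\ell^{-4}$ and $N>C'\ell^{-3}$, which proves Theorem 2(i).

For $\alpha\ge C_0\ell$ and small $\nu$, this bound is at most $C\ell^{-3}$. This completes the proof of Theorem 2(ii). ∎
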